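\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\hs}[1]{\lVert#1\rVert_{\mathrm{HS}}}
\newcommand{\skpr}[2]{\langle#1\,|\,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\theoremstyle{plain}
\newtheorem{Satz}{Theorem}[section]
\newtheorem{Lem}[Satz]{Lemma}
\newtheorem{Kor}[Satz]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Satz]{Definition}

\begin{document}
\title{Closing in on P\'al's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
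We show that the least volume of a convex body of minimum width $1$ in $\RR^d$ is $(p+o(1))^d$ times the volume of the unit ball, where $1/4<p\leq p_*<0.3139$. Both estimates improve the classical bounds for P\'al's problem by exponential factors. The explicit constant $p_*$ is the exact rate for bodies with the symmetries of a regular simplex. Moreover, we deduce from the symmetric Mahler inequality the sharp form of P\'al's inequality over all $d$-dimensional normed spaces, and with it Makai's conjecture on lattice width.
\end{abstract}

\textbf{MSC(2020):} 52A40, 52A23, 52A21, 52C07

\section{Introduction}
In 1921, P\'al \cite{Pal} proved that the regular triangle has the least area among planar convex bodies of given minimum width. The same question in $\RR^d$ is known as \emph{P\'al's problem}. It is also called the convex Kakeya problem, since a convex body has minimum width at least $1$ exactly when it contains a unit segment in every direction. It is open for all $d\geq3$.

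Every minimizer is \emph{reduced} in the sense of Heil \cite{Heil}: each proper convex subset has smaller minimum width. This rules out the regular simplex for $d\geq 3$, and Heil proposed a candidate with tetrahedral symmetry in $\RR^3$. P\'al's problem also motivated Gonz\'alez Merino, Jahn, Polyanskii, and Wachsmuth \cite{GJPW} to construct the first reduced polytope in $\RR^3$.

In high dimensions, the first thing to find is the exponential rate of the minimum. Write the least volume of a convex body of minimum width $1$ as $p_d^{\,d}$ times the volume of the unit ball. The bounds known to us are the following.
\begin{itemize}
\item The Rogers--Shephard inequality \cite{RS57} gives $p_d\geq 1/4$. For large $d$, this is much stronger than Firey's bound \cite{Firey}.
\item The regular simplex gives $p_d\leq\sqrt{e/(8\pi)}+o(1)=0.3288\ldots+o(1)$.
\item For bodies of constant width, the corresponding rate is at least $0.366$ by Schramm \cite{Schramm}. Arman, Bondarenko, Nazarov, Prymak, and Radchenko \cite{ABNPR} showed that it is less than $0.45$, and so less than the rate $1/2$ of the ball.
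\end{itemize}
We prove that $p_d$ converges and that neither of the first two bounds is its limit. Section~\ref{sec:lower} shows that the limit exceeds $1/4$. In Section~\ref{sec:polytope}, we construct polytopes which are exponentially smaller than the regular simplex. We also show that they solve P\'al's problem, up to a subexponential factor, among all bodies with the symmetries of the simplex.

The simplex becomes extremal again when the norm is allowed to vary, see Section~\ref{sec:norms}. This gives an inequality conjectured by Makai \cite{Makai} in 1978. The deduction is short, and it is the only place where we use the recent preprint \cite{Mahler} proving the symmetric Mahler conjecture.

\section{Notation and basic results}
We write $\skpr{x}{y}$ and $\norm{x}$ for the Euclidean inner product and norm, $B(x,r)$ for closed balls, and $B=B(0,1)$. A \emph{convex body} is a compact convex set with interior points. The convex hull, the polar, and the volume of $A\subseteq\RR^d$ are $\co(A)$, $A^\circ$, and $\abs{A}$. The \emph{volume radius} is $\vr(A)=(\abs{A}/\abs{B})^{1/d}$. Recall that $\abs{B}=(2\pi e/d)^{d/2}e^{o(d)}$.

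Let $h(K,\cdot)$ be the support function of $K$, and let $w(K,u)=h(K,u)+h(K,-u)$. The \emph{minimum width} $\omega(K)$ is the minimum of $w(K,\cdot)$ on the unit sphere. Since $w(K,\cdot)=h(K-K,\cdot)$, we have $\omega(K)\geq1$ if and only if $B\subseteq K-K$.

\begin{Def}
Let $p_d$ be the infimum of $\vr(K)/\omega(K)$ over all convex bodies $K\subseteq\RR^d$.
\end{Def}

The argument of Rogers and Shephard \cite{RS57} gives the following estimate.

\begin{Lem}\label{lem:rs}
For every convex body $K$ and $\lambda>0$, we have $\vr(K-\lambda K)\leq(1+\sqrt\lambda)^2\vr(K)$.
\end{Lem}
\begin{proof}
Let $t=1/(1+\sqrt\lambda)$ and $\mu=t\lambda+1-t$. If $z=a-\lambda b$ with $a,b\in K$, then $K\cap(\mu K+tz)$ contains $ta+(1-t)K$. Hence
\[
\mu^d\abs{K}^2=\int_{\RR^d}\abs{K\cap(\mu K+y)}\,dy\geq t^d\abs{K-\lambda K}\,(1-t)^d\abs{K}.
\]
Finally, $\mu/(t(1-t))=(1+\sqrt\lambda)^2$.
\end{proof}

\begin{Satz}\label{thm:limit}
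The limit $p=\lim_{d\to\infty}p_d$ exists, and $p=\inf_dp_d\geq1/4$.
\end{Satz}
\begin{proof}
Let $K\subseteq\RR^d$ and $L\subseteq\RR^k$ have minimum width $1$ and contain the origin in their interiors. Denote their gauges by $\norm{\cdot}_K$ and $\norm{\cdot}_L$. The body $M\subseteq\RR^{d+k}$ with gauge $(\norm{x}_K^2+\norm{y}_L^2)^{1/2}$ has support function $(h(K,u)^2+h(L,v)^2)^{1/2}$. The triangle inequality in $\RR^2$ gives $\omega(M)\geq1$. The formula $\vr(K)^d=(2\pi)^{-d/2}\int e^{-\norm{x}_K^2/2}dx$ gives $\vr(M)^{d+k}=\vr(K)^d\vr(L)^k$. Thus $p_d^{\,d}$ is submultiplicative, and Fekete's lemma applies. Lemma~\ref{lem:rs} with $\lambda=1$ yields $p_d\geq1/4$.
\end{proof}

\section{Beyond the Rogers--Shephard bound}\label{sec:lower}
This section is devoted to the lower bound.

\begin{Satz}\label{thm:lower}
We have $p>1/4$. In other words, there is an absolute constant $\delta>0$ such that every convex body $K\subseteq\RR^d$ satisfies
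\[
\abs{K}\geq\bigl(\tfrac14+\delta\bigr)^d\,\omega(K)^d\,\abs{B}.
\]
\end{Satz}

If $p=1/4$, the midpoints of the unit chords of an almost optimal body must have variance at least $1/8-o(1)$. We shall choose these midpoints so regularly that the Gaussian Poincar\'e inequality gives the reverse estimate. The resulting case of equality is algebraically impossible.

Three lemmas precede the proof. All objects depend on $d$, and asymptotic notation refers to $d\to\infty$. Call a sequence of convex bodies $K\subseteq\RR^d$ \emph{critical} if $B\subseteq K-K$ and $\vr(K)\to1/4$. We have to show that there is no critical sequence. If $K$ is critical, Lemma~\ref{lem:rs} gives $\vr(K-K)\to1$. It also shows that $K+\eta B\subseteq(1+\eta)K-\eta K$ is critical whenever $\eta\to0$.

Let $K$ be critical. A set $L\subseteq K$ is \emph{large} if $\abs{L}\geq e^{-o(d)}\abs{K}$. A random pair $(A,A')$ of points of $K$ is \emph{spread} if $A-A'$ has a density bounded by $e^{o(d)}/\abs{B}$. Given such a pair and an independent point $W$, uniform in a large set $L$, put
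\begin{equation}\label{eq:mid}
X=\tfrac12(A+W),\qquad X'=\tfrac12(A'+W).
\end{equation}
The density of $X-X'$ is at most $2^de^{o(d)}/\abs{B}$. Given $X-X'$, the density of $X$ is at most $2^d/\abs{L}$. Therefore
\begin{equation}\label{eq:density}
(X,X')\in K\times K\text{ has a density bounded by }e^{o(d)}/\abs{K}^2.
\end{equation}

By $G,G',G_1,\ldots$ we denote independent centered Gaussian vectors with covariance $I/d$. We write $\Var Y=\EE\norm{Y-\EE Y}^2$ and use the normalized Hilbert--Schmidt norm $\hs{T}^2=\frac1d\tr(T^\top T)=\EE\norm{TG}^2$. For $\rho,\sigma>0$ with $\rho^2+\sigma^2=1$, put $T_\rho f(z)=\EE f(\rho z+\sigma G')$. If $f:\RR^d\to\RR^d$ has at most linear growth, then $T_\rho f$ is smooth, and its derivative is
\begin{equation}\label{eq:stein}
D(T_\rho f)(z)=\frac{\rho d}{\sigma}\,\EE\bigl[f(\rho z+\sigma G')\,G'^\top\bigr].
\end{equation}

\begin{Lem}\label{lem:bounded}
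Let $K$ be critical. Then some ball of radius $1/2$ meets $K$ in a large set. Furthermore, after a translation of $K$, the set $K'=K\cap3B$ satisfies
\[
\EE\dist(G,K'-K')^2\to0\qquad\text{and}\qquad\EE h(K',G)\leq\tfrac12+o(1).
\]
\end{Lem}
\begin{proof}
Let $Z$ be uniform in $B$, let $A$ be the point of least norm in $K\cap(K+Z)$, and let $A'=A-Z$. This pair is spread. Take any large set $L$ and define $X,X'$ by \eqref{eq:mid}. Write the bound in \eqref{eq:density} as $e^\gamma/\abs{K}^2$ with $\gamma=o(d)$, and put $g(x)=\abs{K\cap B(x,1/2)}/\abs{K}$. Since $\norm{X-X'}\leq1/2$, we have
\begin{equation}\label{eq:bulk}
\PP\bigl(g(X')\leq\tfrac12e^{-\gamma}\bigr)\leq\tfrac12.
\end{equation}
Taking $L=K$, we find a large set $L_0=K\cap B(x_0,1/2)$.

Now take $L=L_0$. By \eqref{eq:bulk}, $\EE g(X')\geq e^{-o(d)}$. This expectation is the average of $\PP(X'\in B(x,1/2))$ over $x\in K$. So for some $x_1$, the event $X'\in B(x_1,1/2)$ has probability $e^{-o(d)}$. On this event, $A'=2X'-W$ lies within distance $3/2$ of $2x_1-x_0$, and $A$ within distance $5/2$. Translate $2x_1-x_0$ to the origin. Then $\abs{(K'-K')\cap B}\geq e^{-o(d)}\abs{B}$.

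The density of $G$ is at least $e^{-o(d)}/\abs{B}$ on $B$, so $\PP(G\in K'-K')\geq e^{-o(d)}$. The first estimate now follows from the Gaussian concentration inequality $\EE\exp(\frac d4\dist(G,C)^2)\leq1/\PP(G\in C)$, valid for all Borel sets $C$, see \cite{Maurey}.

For the second estimate, put $h=h(K'-K',\cdot)$ and fix $\rho,t\in(0,1)$. The map $y=T_\rho\nabla h$ takes values in $K'-K'\subseteq6B$. It is the gradient of a convex function, so $Dy$ is positive semidefinite. Bessel's inequality and \eqref{eq:stein} give $\hs{Dy}^2\leq36/\sigma^2$. Integration by parts gives
\[
\EE\tr Dy(G)=d\,\EE\skpr{y(G)}{G}=d\rho\,\EE\skpr{\nabla h(G)}{G}=d\rho\,\EE h(G).
\]
The map $z\mapsto z+ty(z)$ is a diffeomorphism. Since $\log(1+s)\geq s-s^2/2$ for $s\geq0$, the differential entropy of $U=G+ty(G)$ satisfies
\[
\Ent(U)=\Ent(G)+\EE\log\det(I+tDy(G))\geq\log\abs{B}+d\Bigl(t\rho\,\EE h(G)-\frac{18t^2}{\sigma^2}\Bigr)-o(d).
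\]
On the other hand, $\EE\norm{U}_{K-K}\leq1+t$. Comparison with the density proportional to $\exp(-d\norm{u}_{K-K}/(1+t))$ yields
\[
\Ent(U)\leq d+\log\bigl(d!\,d^{-d}(1+t)^d\abs{K-K}\bigr)\leq\log\abs{B}+dt+o(d).
\]
Hence $\limsup\rho\,\EE h(G)\leq1+18t/\sigma^2$. Let $t\to0$ and then $\rho\to1$, and note that $\EE h(G)=2\EE h(K',G)$.
\end{proof}

The next proof takes midpoints repeatedly. A similar iteration is used in \cite{CHMT} for a different volume problem.

\begin{Lem}\label{lem:variance}
Let $K$ be critical, let $(A,A')$ be spread, and let $c\in\RR^d$. Then
\[
\EE\norm{A-c}^2+\EE\norm{A'-c}^2\geq\tfrac34-o(1).
\]
\end{Lem}
\begin{proof}
Otherwise, the left-hand side is at most $2\alpha$ along a subsequence, with a constant $\alpha<3/8$. Suppose that a ball of constant radius $r$ meets $K$ in a large set $L$. Define $X,X'$ by \eqref{eq:mid} and put $c'=\frac12(c+\EE W)$. Then
\[
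\EE\min\bigl\{\norm{X-c'}^2,\norm{X'-c'}^2\bigr\}\leq\tfrac14(\alpha+\Var W)\leq\tfrac14(\alpha+r^2).
\]
Let $r'>0$ be a constant with $r'^2>\frac14(\alpha+r^2)$. By Markov's inequality, one of $X,X'$ lies in $B(c',r')$ with probability bounded away from $0$. By \eqref{eq:density}, the set $K\cap B(c',r')$ is large.

Lemma~\ref{lem:bounded} lets us start with $r=1/2$. Since $\alpha/3<1/8$, a bounded number of steps leads to a large set in a ball of radius $r$ with $r^2<1/8$. Two independent uniform points of this set have mean square distance at most $2r^2$. Fix $s$ with $\sqrt2\,r<s<1/2$. Markov's inequality gives
\[
\int_{sB}\psi(z)^d\,dz\geq e^{-o(d)}\abs{K},\qquad\text{where }\psi(z)=\Bigl(\frac{\abs{K\cap(K+z)}}{\abs{K}}\Bigr)^{1/d}.
\]
The integral equals $\int_0^1d\,\lambda^{d-1}\abs{Q_\lambda}\,d\lambda$, where $Q_\lambda=sB\cap\{\psi\geq\lambda\}$. So some $\lambda$ satisfies $\lambda^{d-1}\abs{Q_\lambda}\geq e^{-o(d)}\abs{K}$. Put $q=\vr(Q_\lambda)\leq s$. Then $\lambda$ is bounded away from $0$, and $\lambda q\geq\frac14-o(1)$.

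By the Brunn--Minkowski inequality, $\psi$ is concave on $K-K\supseteq B$. For $0<t<1$, we thus have $\psi\geq t\lambda$ on $tQ_\lambda+(1-t)B$, a set of volume radius at least $tq+1-t$. Since $\int\psi^d=\abs{K}$, we get $t\lambda(tq+1-t)\leq\vr(K)$. The choice $t=1/(2-2q)$ gives $\lambda\leq1-q+o(1)$. Consequently,
\[
\tfrac14-o(1)\leq q(1-q)\leq s(1-s)<\tfrac14,
\]
a contradiction.
\end{proof}

\begin{Lem}\label{lem:selection}
Let $K$ be critical. There are numbers $\rho\to1$, smooth even Lipschitz maps $m:\RR^d\to\RR^d$, and measurable fields $S$ of symmetric matrices with $-I\preceq S\preceq I$, such that
\[
\EE\dist\bigl(m(G)\pm\tfrac\rho2G,K\bigr)^2\to0\qquad\text{and}\qquad\EE\hs{2Dm(G)-S(G)}^2\to0.
\]
\end{Lem}
\begin{proof}
Take $K'$ from Lemma~\ref{lem:bounded}. Choose positive $\eps_0\to0$ with $\EE\dist(G,K'-K')^2\leq\eps_0$ and $\EE h(K',G)\leq\frac12+\eps_0$. For $\eps>0$, let $m_\eps(z)$ be the unique minimizer over $v\in\RR^d$ of
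\begin{equation}\label{eq:penalty}
\eps^{-1}\bigl(\dist(v+\tfrac z2,K')^2+\dist(v-\tfrac z2,K')^2\bigr)+\norm{v}^2.
\end{equation}
The map $m_\eps$ is even. Let $R(u)$ be $u$ minus its nearest point in $K'$. Then
\[
R(m_\eps(z)+\tfrac z2)+R(m_\eps(z)-\tfrac z2)+\eps m_\eps(z)=0.
\]
For two values of $z$, denote the increments of $z$, of $m_\eps$, and of the two $R$-terms by $\Delta z$, $\Delta m$, $n_1$, and $n_2$. The standard inequality $\norm{R(u)-R(v)}^2\leq\skpr{R(u)-R(v)}{u-v}$ gives
\[
\eps\norm{\Delta m}^2\leq\tfrac12\skpr{n_1-n_2}{\Delta z}-\norm{n_1}^2-\norm{n_2}^2\leq\tfrac18\norm{\Delta z}^2.
\]
For $\eps\leq1$, the map $x_\eps(z)=m_\eps(z)+z/2$ is therefore $\eps^{-1/2}$-Lipschitz.

Next, we choose $\eps$. Let $F(\eps)$ be the expected minimum of \eqref{eq:penalty} at $z=G$, and let $b(\eps)=\eps^{-1}\EE\dist(x_\eps(G),K')^2$. Testing \eqref{eq:penalty} with the midpoint of a chord of $K'$ whose difference vector is nearest to $z$ gives $F(\eps_0)\leq10$. Testing the problem for $2\eps$ with $m_\eps$ gives $F(2\eps)\leq F(\eps)-b(\eps)$. So the values $b(2^j\eps_0)$, $j\geq0$, have sum at most $10$. Since $\eps_0\to0$, we can choose $\eps\in[\eps_0,1]$ with $b(\eps)\to0$. Put $x=x_\eps$ and $\beta=\sqrt{\eps_0}+\sqrt{b(\eps)}$, so that $\beta\to0$.

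Let $Z,\tilde Z$ be arbitrarily coupled copies of $G$. We have $\EE\skpr{x(Z)}{Z}=\frac12$, because $m_\eps$ is even. We also have $\skpr{x(Z)}{\tilde Z}\leq h(K',\tilde Z)+\dist(x(Z),K')\norm{\tilde Z}$. Hence
\begin{equation}\label{eq:coupling}
\EE\skpr{x(Z)}{\tilde Z-Z}\leq\eps_0+\sqrt{\eps\,b(\eps)}\leq\beta\sqrt\eps.
\end{equation}

Set $\sigma=\beta^{1/4}$, $\rho=\sqrt{1-\sigma^2}$, and $m=T_\rho m_\eps$. Since $m(z)\pm\frac\rho2z=T_\rho x(\pm z)$, Jensen's inequality gives the first assertion.

Put $J=\rho^{-1}D(T_\rho x)=\frac12(I+S_0)$, where $S_0=2\rho^{-1}Dm$. The operator norm of $J$ is at most $\eps^{-1/2}$. Choose a measurable polar decomposition $J=OP$, with $O$ orthogonal and $P$ positive semidefinite. Apply \eqref{eq:coupling} to $Z=\rho G+\sigma G'$ and $\tilde Z=\rho G+\sigma O(G)G'$. By \eqref{eq:stein}, this gives
\[
\frac{\sigma^2}{d}\,\EE\bigl(\tr P(G)-\tr J(G)\bigr)\leq\beta\sqrt\eps.
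\]
Since $P^2\preceq\eps^{-1/2}P$, we have
\[
d\,\hs{J-P}^2=\tr\bigl((O-I)P^2(O-I)^\top\bigr)\leq2\eps^{-1/2}(\tr P-\tr J).
\]
Thus $\EE\hs{J(G)-P(G)}^2\leq2\sqrt\beta\to0$.

So the mean square distance from $I+S_0(G)$ to the cone of positive semidefinite matrices tends to $0$. As $S_0$ is odd, the same holds for $I-S_0(G)$. Take the symmetric part of $S_0$ and truncate its eigenvalues to $[-1,1]$. The squared error of this operation is at most the sum of the two squared distances. Multiplying the result by $\rho$, we obtain $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $p=1/4$. Then there is a critical sequence $K$, and we take $\rho,m,S$ from Lemma~\ref{lem:selection}. For suitable $\eta\to0$, the event
\[
m(G)\pm\tfrac\rho2G\in K+\eta B,\qquad\norm{G}\geq1-d^{-1/4}
\]
has probability $1-o(1)$. Conditioned on it, the points $m(G)\pm\frac\rho2G$ form a spread pair in the critical body $K+\eta B$. Lemma~\ref{lem:variance} with $c=\EE m(G)$ gives $2\Var m(G)+\frac12\geq\frac34-o(1)$. Hence $M=2m$ satisfies $\Var M(G)\geq\frac12-o(1)$.

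Expand the even map $M=M_0+M_2+M_4+\cdots$ in Hermite polynomials with respect to $G$, and put $\Lambda=DM_2$. Then $\Lambda(z)$ is linear in $z$, and $\Lambda(z)v=\Lambda(v)z$. Moreover,
\begin{align*}
\EE\hs{S(G)}^2+o(1)&=\EE\hs{DM(G)}^2=\sum_kk\,\EE\norm{M_k(G)}^2\\
&\geq2\Var M(G)+\tfrac12\EE\hs{DM(G)-\Lambda(G)}^2.
\end{align*}
Since $\hs{S}\leq1$, the last term tends to $0$ and $\EE\hs{S(G)}^2\to1$. Write $\approx$ between random vectors or matrices whose difference tends to $0$ in mean square. Using $\hs{I-S^2}^2\leq1-\hs{S}^2$, we have shown that
\begin{equation}\label{eq:clifford}
S(G)\approx\Lambda(G),\qquad S(G)^2\approx I.
\end{equation}

Let $S_i=S(G_i)$. By the linearity of $\Lambda$, we have $\sqrt2\,S((G_1+G_2)/\sqrt2)\approx S_1+S_2$. Both sides have operator norm at most $2$, so we may square them. This gives $S_1S_2\approx-S_2S_1$. By the symmetry of $\Lambda$, we also have $S_2G_3\approx S_3G_2$.

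Consider the vectors $Y_{ijk}=S_iS_jG_k$ with $\{i,j,k\}=\{1,2,3\}$. They are asymptotically antisymmetric in the first two indices and symmetric in the last two. As in the classical braid lemma of differential geometry,
\[
Y_{123}\approx Y_{132}\approx-Y_{312}\approx-Y_{321}\approx Y_{231}\approx Y_{213}\approx-Y_{123}.
\]
Thus $Y_{123}\approx0$. But \eqref{eq:clifford} gives $\EE\norm{Y_{123}}^2=\frac1d\EE\tr(S_1^2S_2^2)\to1$. This contradiction shows that $p>1/4$. The inequality in every dimension follows from $p=\inf_dp_d$.
\end{proof}

\section{A polytope of small volume}\label{sec:polytope}
We now turn to the upper bound. For $a>0$ and $x\geq0$, let
\[
V_a(x)=ax-\tfrac14a^2+\tfrac12\max\{x-a,0\}^2,
\]
and put
\[
c(a)=\int_0^\infty e^{-V_a(x)}dx=e^{a^2/4}\,\frac{1-e^{-a^2}}{a}+e^{-a^2/4}\int_a^\infty e^{-x^2/2}dx.
\]
We have $c(1.2)<1.1127$, while $c(a)$ tends to $\sqrt{\pi/2}$ as $a\to0$ and to $\infty$ as $a\to\infty$. So $c$ attains its minimum $c_*$. Define
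\[
p_*=\frac{c_*}{2\sqrt\pi}<0.3139.
\]
Numerically, $p_*\approx0.31387$, and the minimum is attained at $a\approx1.19$.

\begin{Satz}\label{thm:symmetric}
The infimum of $\vr(K)/\omega(K)$ over all convex bodies $K\subseteq\RR^d$ that are invariant under the symmetry group of a regular simplex tends to $p_*$ as $d\to\infty$. In particular, $p\leq p_*$.
\end{Satz}

Put $N=d+1$ and identify $\RR^d$ with the hyperplane $\{x\in\RR^N:\sum_ix_i=0\}$. The group acts by permuting coordinates. Let $x_{(1)}\geq\cdots\geq x_{(N)}$ be the sorted coordinates of $x$, and call $s_i(x)=x_{(i)}-x_{(i+1)}$, $1\leq i\leq d$, its \emph{gaps}.

A \emph{profile} is a concave sequence $\varphi_0,\ldots,\varphi_N$ with $\varphi_0=\varphi_N=0$ and all other terms positive. It defines the set
\[
P_\varphi=\Bigl\{x:\sum_{i=1}^d\varphi_is_i(x)\leq1\Bigr\}.
\]
The sum equals $\sum_{i=1}^N(\varphi_i-\varphi_{i-1})x_{(i)}$. By concavity, this is the largest inner product of $x$ with a permutation of the vector $(\varphi_i-\varphi_{i-1})_i$. Thus $P_\varphi$ is a polytope, the polar of a permutohedron. The gaps map each of the $N!$ chambers linearly onto the positive orthant, with Jacobian $\sqrt N$. Hence
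\begin{equation}\label{eq:volume}
\abs{P_\varphi}=\frac{N!}{\sqrt N}\cdot\frac1{d!\,\varphi_1\cdots\varphi_d}=\frac{\sqrt N}{\varphi_1\cdots\varphi_d}.
\end{equation}
The first lemma reduces the problem to these polytopes. The second provides the best profile.

\begin{Lem}\label{lem:reduction}
Every invariant convex body $K$ lies in a polytope $P_\varphi$ with $\abs{P_\varphi}\leq e^{o(d)}\abs{K}$, uniformly in $K$.
\end{Lem}
\begin{proof}
The set $\Sigma$ of gap vectors of points of $K$ is a convex body. Let $s\in\Sigma$ maximize $s_1\cdots s_d$, and put $\varphi_i=1/(ds_i)$ and $\varphi_0=\varphi_N=0$. By optimality, $\sum_i\varphi_is_i'\leq1$ for all $s'\in\Sigma$. Moving two consecutive coordinates of a point towards each other keeps it in $K$. Applied to a point with gaps $s$, this gives $\varphi_{i-1}-2\varphi_i+\varphi_{i+1}\leq0$. So $\varphi$ is a profile, and $K\subseteq P_\varphi$. It remains to show that $\abs{\Sigma}\geq e^{d-o(d)}s_1\cdots s_d$.

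The sum of the $i$ largest coordinates of $x$ is $\sum_j\Gamma_{ij}s_j(x)$, where $\Gamma_{ij}=\min\{i,j\}-ij/N$. By Rado's theorem \cite{Rado}, every vector majorized by $x$ is a convex combination of permutations of $x$. So $\Sigma$ contains every $s'\geq0$ with $\Gamma s'\leq\Gamma s$ coordinatewise.

Put $w_{ij}=\Gamma_{ij}s_j$ and $n_i=\min\{i,N-i\}$. Concavity gives $\varphi_j\geq\varphi_i\Gamma_{ij}/\Gamma_{ii}$, that is, $w_{ij}\leq w_{ii}$. Exchanging $i$ and $j$, we also get
\[
\frac{w_{ij}}{w_{ii}}\geq\frac{\Gamma_{ij}}{\Gamma_{ii}}\cdot\frac{\Gamma_{ij}}{\Gamma_{jj}}\geq\frac12\cdot\frac23\qquad\text{for }\abs{i-j}\leq\frac{n_i}2.
\]
It follows that $\sum_jw_{ij}^2\leq(3/n_i)(\sum_jw_{ij})^2$.

Fix $\theta\in(0,1)$, and let $E_1,\ldots,E_d$ be independent standard exponential variables. By the inequalities of Markov and Chebyshev, the event $\theta\sum_jw_{ij}E_j\leq\sum_jw_{ij}$ has probability at least
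\[
\max\Bigl\{1-\theta,\ 1-\frac{3}{n_i(1-\theta)^2}\Bigr\}.
\]
These $d$ events are decreasing, so they are positively correlated by Harris's inequality \cite{Harris}. Their intersection therefore has probability $e^{-o(d)}$. This remains true after removing the event $\sum_jE_j<\theta d$, whose probability is exponentially small.

On what is left, $(E_j)_j$ has density at most $e^{-\theta d}$, and $(\theta s_jE_j)_j\in\Sigma$. Hence $\abs{\Sigma}\geq\theta^de^{\theta d-o(d)}s_1\cdots s_d$. Now let $\theta\to1$.
\end{proof}

\begin{Lem}\label{lem:profile}
There is a continuous, concave, increasing function $f$ on $[0,1]$ with $f(0)=0$ and the following properties.
\begin{enumerate}
\item[(a)] $\int_0^1\log f=-\log c_*-\frac12$.
\item[(b)] For $0\leq\lambda\leq1$, the function $f_\lambda(t)=\min\{\lambda f(t),(1-\lambda)f(1-t)\}$ satisfies $\int_0^1(f_\lambda')^2\leq\frac12$.
\item[(c)] If $\chi$ is concave, nondecreasing, and piecewise linear on $[0,1]$ with $\chi(0)=0$, then $\int_0^1\chi/f\leq\bigl(\int_0^{1/2}(\chi')^2\bigr)^{1/2}$.
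\end{enumerate}
\end{Lem}
\begin{proof}
Let $a$ minimize $c$, and let $X\geq0$ have density $e^{-V_a}/c_*$. Since $\partial_aV_a(x)=\min\{x,a\}-a/2$, the condition $c'(a)=0$ reads
\begin{equation}\label{eq:critical}
\EE\min\{X,a\}=a/2.
\end{equation}
In particular, $\PP(X>a)\leq1/2$.

We also have $a>1$. Otherwise, shifting $x\in[0,a/2]$ by $a/2$, $a$, or $3a/2$ raises $V_a(x)$ by at most $1/2$, $9/8$, or $2$, respectively. As $e^{-1/2}+e^{-9/8}+e^{-2}>1$, this gives $\PP(X>a/2)>1/2$. Since $\PP(X>x)$ is convex in $x\geq0$, we get $\int_0^a\PP(X>x)\,dx>a/2$, contrary to \eqref{eq:critical}.

Put $Y=V_a'(X)=\max\{X,a\}$ and $\kappa=\EE Y^2-a^2$. Integration by parts gives $\EE XY=1$. From \eqref{eq:critical} and the identities
\[
XY=a\min\{X,a\}+Y^2-a^2,\qquad V_a(X)=a\min\{X,a\}-\tfrac14a^2+\tfrac12(Y^2-a^2),
\]
we obtain $\kappa=1-a^2/2$ and $\EE V_a(X)=1/2$.

Define $\xi(t)\geq0$ by $\PP(X>\xi(t))=t$, and let $f(t)=e^{-V_a(\xi(t))}/c_*$ for $t>0$. Then (a) holds. Furthermore, $\xi'=-1/f$ and $f'=\max\{\xi,a\}$, so $f$ is increasing and concave. We also get
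\begin{equation}\label{eq:energy}
\int_0^t(f')^2\leq\kappa+a^2t.
\end{equation}

For (b), we may assume that $1/2\leq\lambda<1$. The two terms in $f_\lambda$ agree at a single point $t_0\leq1/2$. Since $f(t)/t$ is nonincreasing, we have $t_0\leq1-\lambda$. By \eqref{eq:energy},
\begin{align*}
\int_0^1(f_\lambda')^2&\leq\lambda^2(\kappa+a^2t_0)+(1-\lambda)^2\bigl(\kappa+a^2(1-t_0)\bigr)\\
&\leq\kappa+(a^2-2\kappa)\lambda(1-\lambda)\leq\tfrac12\kappa+\tfrac14a^2=\tfrac12,
\end{align*}
where we used $a^2-2\kappa=2a^2-2>0$.

For (c), integration by parts gives $\int_0^1\chi/f=\int_0^1\chi'\xi$. The function $\min\{\xi,a\}$ has values in $[0,a]$ and integral $a/2$, and $\chi'$ is nonincreasing. So $\int_0^1\chi'\min\{\xi,a\}\leq a\int_0^{1/2}\chi'$. The remainder $\xi-\min\{\xi,a\}=f'-a$ vanishes on $[1/2,1]$. Thus $\int_0^1\chi'\xi\leq\int_0^{1/2}\chi'f'$. Now apply the Cauchy--Schwarz inequality and \eqref{eq:energy} with $t=1/2$.
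\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
For the upper bound, take the profile with $\varphi_i=f(i/N)$ for $1\leq i\leq d$. Let $z$ be a sorted vector with gaps $s_i$. For $\theta\in[0,1]^d$, let $x$ be the sorted vector with gaps $\theta_is_i$. The gauges of $x$ and $x-z$ with respect to $P_\varphi$ are $\sum_i\varphi_i\theta_is_i$ and $\sum_i\varphi_{N-i}(1-\theta_i)s_i$. By the minimax theorem, we can choose $\theta$ so that both are at most
\[
\max_{0\leq\lambda\leq1}\sum_{i=1}^df_\lambda(\tfrac iN)s_i
=\max_{0\leq\lambda\leq1}\sum_{i=1}^N\bigl(f_\lambda(\tfrac iN)-f_\lambda(\tfrac{i-1}N)\bigr)z_i\leq\frac{\norm{z}}{\sqrt{2N}}.
\]
The last step uses the Cauchy--Schwarz inequality and Lemma~\ref{lem:profile}(b). Hence $P_\varphi-P_\varphi$ contains $\sqrt{2N}B$. By \eqref{eq:volume} and Lemma~\ref{lem:profile}(a), we have $\abs{P_\varphi}^{1/d}\to c_*\sqrt e$. Therefore
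\[
\frac{\vr(P_\varphi)}{\omega(P_\varphi)}\leq\frac{c_*\sqrt e+o(1)}{\sqrt{2\pi e/d}\,\sqrt{2N}}=p_*+o(1).
\]

For the lower bound, Lemma~\ref{lem:reduction} and scaling allow us to assume that $K=P_\varphi$ and $\omega(K)=\sqrt{2N}$. Replacing $K$ by $-K$ reverses $\varphi$, so we may assume that $\varphi$ attains its maximum at an index at least $N/2$.

Consider the profile $\psi_i=\min\{\varphi_i,\varphi_{N-i}\}$, and put $u_i=\psi_i-\psi_{i-1}$ and $k=\lfloor N/2\rfloor$. Since $K\subseteq P_\psi=-P_\psi$, we have $w(K,u)\leq2$. Thus $\norm{u}^2\leq2/N$. By symmetry, $u_1\geq\cdots\geq u_k\geq0$ and $\sum_{i\leq k}u_i^2\leq1/N$.

Let $\chi$ interpolate the values $\psi_i$ at the points $i/N$, $i\leq k$, and continue its last linear piece up to $1$. Then
\[
\int_0^{1/2}(\chi')^2\leq N\Bigl(\sum_{i\leq k}u_i^2+\tfrac12u_k^2\Bigr)\leq1+\frac1{2k}.
\]
We have $\varphi_i\leq\varphi_k=\psi_k$ for $i\leq k$. Since $\varphi_k-\varphi_{k-1}\leq u_k$, concavity gives $\varphi_i\leq\chi(i/N)$ for $i\geq k$. So for $i\leq k$, the smaller of $\varphi_i,\varphi_{N-i}$ equals $\chi(i/N)$, and the larger is at most $\chi(1-i/N)$. As $\chi$ is nondecreasing, parts (a) and (c) of Lemma~\ref{lem:profile} yield
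\[
\frac1N\sum_{i=1}^d\log\varphi_i\leq\int_{1/N}^1\log\chi\leq\int_{1/N}^1\Bigl(\log f+\frac\chi f-1\Bigr)\leq-\log c_*-\frac12+o(1).
\]
By \eqref{eq:volume}, $\abs{K}^{1/d}\geq c_*\sqrt e-o(1)$. This means that $\vr(K)/\omega(K)\geq p_*-o(1)$.
\end{proof}

\section{Changing the norm}\label{sec:norms}
Let $U=-U$ be the unit ball of a norm on $\RR^d$. The minimum width of $K$ in this norm is $\omega_U(K)=\min_{u\neq0}w(K,u)/h(U,u)$, and its Holmes--Thompson volume is $\abs{K}\abs{U^\circ}/\abs{B}$. For P\'al's problem in normed planes, see Averkov \cite{Averkov}. If we minimize over the body and the norm together, the problem has an exact solution in every dimension.

\begin{Satz}\label{thm:normed}
For every convex body $K\subseteq\RR^d$ and every unit ball $U$,
\[
\abs{K}\,\abs{U^\circ}\geq\frac{d+1}{d!}\,\omega_U(K)^d.
\]
Equality holds if and only if $K$ is a simplex and $U$ is a dilate of $K-K$.
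\end{Satz}

The case $U=K-K$ was proved by Eggleston \cite{Eggleston} for $d=2$ and conjectured in general by Makai \cite{Makai}. The extremal simplex has constant width in its norm, so it is a reduced polytope of that space.

The proof combines two known results. Consider the body
\[
C=\co\bigl((K\times\{1\})\cup(-K\times\{-1\})\bigr)\subseteq\RR^{d+1}.
\]
Rogers and Shephard \cite{RS58} proved that
\begin{equation}\label{eq:rs58}
\abs{C}\leq\frac{2^{d+1}}{d+1}\abs{K},
\end{equation}
with equality exactly for simplices. The symmetric Mahler inequality \cite{Mahler} states that $\abs{L}\abs{L^\circ}\geq4^n/n!$ for every convex body $L=-L$ in $\RR^n$.

\begin{proof}[Proof of Theorem~\ref{thm:normed}]
A point $(u,t)$ belongs to $C^\circ$ if and only if $h(K,-u)-1\leq t\leq1-h(K,u)$. Since $w(K,\cdot)$ is the gauge of $(K-K)^\circ$, we get
\[
\abs{C^\circ}=\int_{\RR^d}\max\{2-w(K,u),0\}\,du=\frac{2^{d+1}}{d+1}\abs{(K-K)^\circ}.
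\]
The Mahler inequality for $C$ and \eqref{eq:rs58} now give
\[
\frac{4^{d+1}}{(d+1)!}\leq\abs{C}\abs{C^\circ}\leq\frac{4^{d+1}}{(d+1)^2}\abs{K}\abs{(K-K)^\circ}.
\]
Thus
\begin{equation}\label{eq:makai}
\abs{K}\,\abs{(K-K)^\circ}\geq\frac{d+1}{d!}.
\end{equation}
Equality here forces equality in \eqref{eq:rs58}. Conversely, if $K$ is a simplex, then $C$ is a cross-polytope, and both steps are equalities. Finally, $\omega_U(K)U\subseteq K-K$. So $\abs{U^\circ}\geq\omega_U(K)^d\abs{(K-K)^\circ}$, with equality exactly when $\omega_U(K)U=K-K$.
\end{proof}

The \emph{lattice width} $\ell(K)$ is the minimum of $w(K,u)$ over $u\in\mathbb{Z}^d\setminus\{0\}$. The following lattice version of P\'al's inequality is Makai's conjecture \cite{Makai}. It was proved for $d=2$ by Fejes T\'oth and Makai and for $d=3$ by Aliev, see \cite{ACFH} and the references there.

\begin{Kor}\label{cor:lattice}
Every convex body $K\subseteq\RR^d$ satisfies
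\[
\abs{K}\geq\frac{d+1}{2^d\,d!}\,\ell(K)^d,
\]
and the constant is best possible.
\end{Kor}
\begin{proof}
The body $\ell(K)(K-K)^\circ$ has no nonzero lattice point in its interior. By Minkowski's theorem, its volume is at most $2^d$. Now use \eqref{eq:makai}. The simplex $\co\{e_1,\ldots,e_d,-e_1-\cdots-e_d\}$ has lattice width $2$ and volume $(d+1)/d!$.
\end{proof}

\section{Concluding remarks}
We have shown that the exponential rate $p$ in P\'al's problem lies strictly between its two classical bounds, and we have determined the rate under the symmetry of the simplex. We have not determined $p$ itself. The proof of Theorem~\ref{thm:lower} is by contradiction and gives no numerical value of $\delta$. We conjecture that $p=p_*$, which would mean that giving up the symmetry saves only a subexponential factor. The exact Euclidean minimizers remain unknown in every dimension $d\geq3$, and so does the answer to the question from \cite{GJPW} whether a reduced polytope can be one of them.

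\end{document}
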